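\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{qst}[thm]{Question}
\newcommand{\OO}{\mathcal O}
\newcommand{\II}{\mathcal I}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\NN}{\mathcal N}
\newcommand{\TT}{\mathcal T}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\numberwithin{equation}{section}

\title[A sharp Severi inequality]{A sharp Severi inequality for singular subvarieties of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $Y$ be an $n$-dimensional subvariety that generates a $q$-dimensional complex abelian variety $A$, and let $X$ be a desingularization of $Y$, of general type. We prove that
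$$\vol(K_X)\ge (n+1)!\,\chi(K_X)+\frac{n-1}{n+2}\,(q-n-1)$$
if $Y$ has arbitrary isolated singularities or, more generally, if no connected component of its singular locus generates $A$. For isolated singularities and $n\ge3$, we show that $\vol(K_X)=(n+1)!\,\chi(K_X)$ exactly when $Y$ is a divisor with canonical singularities.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of results}

A smooth projective $n$-fold $X$ of maximal Albanese dimension satisfies $\vol(K_X)\ge 2\,n!\,\chi(K_X)$. This is the Severi inequality, due to Pardini \cite{Pa} for surfaces and to Barja \cite{Ba} and Zhang \cite{Zh} in general. Barja, Pardini and Stoppino \cite{BPS2} showed that if equality holds and $\chi(K_X)>0$, then $X$ is birationally a double cover of an abelian variety.

So a much stronger bound should hold when the Albanese map is birational onto its image. Smooth ample divisors of abelian varieties suggest the inequality
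\begin{equation}\label{eq:main}
\vol(K_X)\ge (n+1)!\,\chi(K_X).
\end{equation}
For surfaces this is Reid's conjecture $K^2\ge6\chi$ (\cite{Re}, cf.\ \cite[Question 7.13]{BPS1}). After partial results, among them those of Mendes Lopes and Pardini \cite{MP}, it has recently been proved by Du and Ling \cite{DL}, who obtain $K^2\ge 6\chi+2q-6$ and describe the extremal surfaces. Their proof rests on Noether's formula and on intersection theory on normal surfaces. In arbitrary dimension, the constant obtained in \cite{BPS1} is $\frac52\,n!$; see also \cite{Ji}.

In this paper we prove \eqref{eq:main} in every dimension, under a hypothesis on the \emph{position} of the singular locus of the Albanese image. The singularities themselves may be arbitrarily bad. In particular, the Albanese map may contract divisors of the canonical model, and the main work consists in controlling these divisors.

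Let $\Sigma$ be a connected component of the singular locus of a projective variety $Y$. We say that $\Sigma$ is:
\begin{itemize}
\item \emph{vertical}, if some nonzero rational function on $Y$ is regular near $\Sigma$ and vanishes on $\Sigma$;
\item \emph{canonical}, if $Y$ has Gorenstein canonical singularities near $\Sigma$.
\end{itemize}
We call $Y$ \emph{admissible} if every such $\Sigma$ is vertical or canonical. A point is vertical, and so is any $\Sigma$ contained in a fibre of a nonconstant morphism from $Y$.

A subset of an abelian variety $A$ \emph{generates} $A$ if it lies in no translate of a proper abelian subvariety. If $Y$ generates $A$ and $\Sigma$ does not, then $\Sigma$ is vertical.

\begin{thm}\label{thm:severi}
Let $Y$ be a subvariety of dimension $n\ge2$ that generates a $q$-dimensional abelian variety $A$, and let $X$ be a desingularization of $Y$. Assume that $X$ is of general type.

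If $Y$ is admissible (for instance, if it has isolated singularities), then
$$\vol(K_X)\ge (n+1)!\,\chi(K_X)+\frac{n-1}{n+2}\,(q-n-1).$$
\end{thm}

For $n=2$ this is contained in \cite{DL}. For $n\ge 3$ we also describe the varieties on the new Severi line, in the spirit of \cite{BPS2}.

\begin{thm}\label{thm:equality}
In the situation of Theorem \ref{thm:severi}, assume that $n\ge3$ and that every connected component of $\Sing Y$ is a point or is canonical.

Then $\vol(K_X)=(n+1)!\,\chi(K_X)$ if and only if $q=n+1$ and $Y$ has canonical singularities.
\end{thm}

\begin{cor}\label{cor:theta}
In the situation of Theorem \ref{thm:equality} one has $\vol(K_X)\ge(n+1)!$. Equality holds if and only if $Y$ is a theta divisor of a principal polarization of $A$.
\end{cor}

We deduce Theorem \ref{thm:severi} from a statement that does not involve abelian varieties. In it, $\gamma(Y)\ge0$ is a degree of the pinch locus of a general projection of $Y$ to $\PP^{n+1}$, defined in \S\ref{ssec:gauss}.

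\begin{thm}\label{thm:proj}
Let $Y\subset\PP^r$ be an admissible variety of dimension $n\ge2$, let $X$ be a desingularization of $Y$, and let $H$ be the pull-back to $X$ of a hyperplane. Then
$$\vol(K_X+(n+2)H)\ge (n+1)!\,h^0(K_X)+\frac{n-1}{n+2}\,\gamma(Y).$$
\end{thm}

To prove this we reduce modulo $p$, pull canonical forms back by a power of the Frobenius of the ambient space, and expand them in the normal directions of $Y$. The leading coefficients satisfy strong local conditions along the exceptional divisors of $X\to Y$. These conditions depend on the singularities in a complicated way, but they are subadditive and the Cartier operator controls the last of them. A cyclic permutation of $n+1$ indices then bounds their average, with exactly the constant required (Proposition \ref{prop:local}).

Several ingredients are borrowed. The passage from $\PP^r$ to $A$ is Pardini's covering trick \cite{Pa}. The use of Frobenius powers and of Kunz's theorem \cite{Ku} to compare a length with a multiplicity is familiar from Lech's inequality; see \cite{DH} for a recent instance. We count sections by initial monomials as in \cite{LM}. The Gauss and cotangent maps were applied to surfaces in \cite{MP} and \cite{DL}.

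We have not been able to remove the hypothesis on the singular locus, which enters only through Lemma \ref{lem:curve} (i) and (ii).

\begin{qst}
Does \eqref{eq:main} hold for $n\ge3$ when a connected component of $\Sing Y$ is neither vertical nor canonical?
\end{qst}

\section{Preliminary results}

\subsection{Notation and conventions}
Unless otherwise stated, varieties are complex, projective and irreducible. We use additive notation for line bundles. For $\tau\in\mathbb N^{n-1}$ we write $|\tau|=\sum\tau_i$, and we order $\mathbb N^{n-1}$ first by $|\tau|$ and then lexicographically. Length is denoted by $\ell$.

In characteristic $p$, the letter $N$ is a power of $p$, and $\OO^N$ is the subring of $N$-th powers of a ring $\OO$. The symbols $O(\ )$ and $o(\ )$ refer to $N\to\infty$, with $p$ and all the geometric data fixed.

\subsection{The Gauss map}\label{ssec:gauss}
Let $Y\subset\PP^r$ have dimension $n\ge2$; we may assume $r\ge n+3$. Let $\pi\colon X\to Y$ be a desingularization on which the Gauss map to the Grassmannian of $n$-planes is a morphism. Let $\QQ$ be the pull-back of the universal quotient bundle, of rank $r-n$. The number
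$$\gamma(Y):=(c_1(\QQ)+H)^{n-2}c_2(\QQ)$$
is independent of $\pi$. We choose $\pi$ to be an isomorphism over the smooth locus of $Y$.

Let $x_0,\dots,x_n,z,z'$ be general linear forms, and let $H_0\subset X$ be the divisor of $x_0$. The Jacobian of $x_0,\dots,x_n$ is a section of $K_X+(n+1)H$ with divisor $R+F$. Here $F$ is effective and lies over $\Sing Y$, while $R\in|\det\QQ|$ is the locus where the tangent plane meets $\{x_0=\dots=x_n=0\}$. We set
$$G:=R+H_0,\qquad\text{so that}\qquad K_X+(n+2)H\sim G+F.$$
The system $|G|$ is free, and it embeds $X\setminus\pi^{-1}(\Sing Y)$.

Let $\Pi\subset X$ be the degeneracy scheme where the tangent plane meets $\{x_0=\dots=x_n=z=0\}$. Its ideal is generated by sections of $\det\QQ$. Kleiman's transversality theorem \cite{Kl} and the generality of the forms give the following.
\begin{itemize}
\item[(G1)] $\Pi$ is empty or generically reduced of pure codimension $2$. Its class is $c_2(\QQ)$, so $G^{n-2}\Pi=\gamma(Y)$.
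\item[(G2)] No component of $R$ or $\Pi$ lies in $H_0\cup\pi^{-1}(\Sing Y)$.
\item[(G3)] The morphism $\pi'=(x_0:\dots:x_n:z:z')\colon X\to\PP^{n+2}$ is birational onto its image, and it is an immersion at the generic points of $R$ and $\Pi$.
\end{itemize}
For the last assertion, note that meeting the centre of the projection $\pi'$ is a condition of codimension $3$ on an $n$-plane.

Now set $x_0=1$. Where $\pi'$ is an immersion, $\partial_z$ and $\partial_{z'}$ give sections of its normal bundle. There $R$ is the divisor of $\partial_z\wedge\partial_{z'}$, and $\Pi$ is the zero locus of $\partial_{z'}$.

\subsection{Frobenius expansions}\label{ssec:frob}
Let $K$ be a function field in $n$ variables over an algebraically closed field $k$ of characteristic $p$. If $u=(u_1,\dots,u_n)$ is a separating transcendence basis, the monomials $u^\alpha$ with $0\le\alpha_i<N$ form a basis of $K$ over $K^N$. Let $\Tr_u\colon K\to K^N$ be the coefficient of $(u_1\cdots u_n)^{N-1}$.

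The map $g\,du\mapsto \Tr_u(g)^{1/N}du$ on $n$-forms is the iterated Cartier operator, so it does not depend on $u$ \cite[\S1.3]{BK}. Hence, if $x$ is another such basis and $dx=J\,du$, then
\begin{equation}\label{eq:cartier}
\Tr_x(g)=\Tr_u(gJ^{1-N}).
\end{equation}

Fix $x$ and two elements $z,z'\in K$. The ring
$$B:=K[\eps,\delta]/(\eps^N,\delta^N)$$
has a basis over $K^N$ consisting of the $N^{n+2}$ \emph{standard monomials}
$$x^\alpha(z+\eps)^b(z'+\delta)^{b'},\qquad 0\le\alpha_i,b,b'<N.$$
The Hasse derivatives $\partial_\eps^{(i)}$ and $\partial_\delta^{(i)}$, for $i<N$, are $K$-linear and preserve the $k$-span of this basis.

We order the monomials $\eps^j\delta^i$ first by $i+j$ and then by $j$. The \emph{initial term} $g\eps^j\delta^i$ of a nonzero $\Phi\in B$ is its smallest nonzero term. Observe that:
\begin{equation}\label{eq:derive}
\text{if $\Phi$ has initial term $g\eps^j\delta^i$, then $\partial_\delta^{(i)}\Phi$ has initial term $g\eps^j$.}
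\end{equation}
For a $k$-subspace $W\subset B$, let $W_{j,i}\subset K$ consist of $0$ and of the $g$ such that $g\eps^j\delta^i$ is the initial term of an element of $W$. It is a $k$-subspace, and $\dim W=\sum_{j,i}\dim W_{j,i}$.

\subsection{The local estimate}\label{ssec:local}
Keep the notation of \S\ref{ssec:frob}. Let $\OO\subset K$ be the local ring of a smooth closed point, with regular parameters $u=(w,t_1,\dots,t_{n-1})$. Assume that $x_1,\dots,x_n,z,z'\in\OO$ and that there are integers $\varphi,c\ge0$ such that:
\begin{itemize}
\item[(L1)] $dx=J\,du$, where $J$ is $w^\varphi$ times a unit;
\item[(L2)] every integer $\ge c$ is the order of vanishing, on the curve germ $\{t=0\}$, of some polynomial in $x,z,z'$.
\end{itemize}
Condition (L2) holds for some $c$ if $(x,z,z')$ maps this curve birationally onto its image. Indeed, the orders then form a semigroup with greatest common divisor $1$.

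Let $\Lambda\subset B$ be the $\OO^N$-span of the standard monomials. It is a subring, stable under the Hasse derivatives, and each $\Lambda_{j,i}$ is an $\OO^N$-submodule of $\OO$.

Order the monomials $w^st^\tau$ first by $\tau$ and then by $s$. We say that $\Phi\in\Lambda$ has \emph{exponent} $(j,i,\tau,s)$ if its initial term is $g\eps^j\delta^i$ and the smallest monomial of the power series $g$ is $w^st^\tau$. Exponents add under multiplication, as long as the first two entries stay below $N$. Define
\begin{gather*}
\sigma_i(j,\tau):=\min\{s\mid (j,i,\tau,s)\text{ is the exponent of an element of }\Lambda\},\\
\Delta:=\{(j,\tau)\in\mathbb N\times\mathbb N^{n-1}\mid j+|\tau|\le N-1\}.
\end{gather*}
Note that $\#\Delta=N^n/n!+O(N^{n-1})$.

\begin{prop}\label{prop:local}
In the above set-up:
\begin{enumerate}
\item[(i)] $w^{N\varphi}\OO\subset\Lambda_{j,i}$ for all $j,i<N$; in particular $\sigma_i(j,\tau)$ is finite.
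\item[(ii)] One has
$$\sum_{i<N}\ \sum_{(j,\tau)\in\Delta}\sigma_i(j,\tau)\ge\frac{\varphi\,N^{n+2}}{(n+1)!}-O(N^{n+1}).$$
\item[(iii)] Let $e$ be an integer with $1\le e\le\varphi$, and let $\rho_{j,i}$ be the dimension of the image of $\Lambda_{j,i}$ in $\OO/((t)^{N-j}+(w^{Ne}))$. Then
$$\sum_{j,i<N}\rho_{j,i}\le\frac{n\,e\,N^{n+2}}{(n+1)!}+O(N^{n+1}).$$
\end{enumerate}
\end{prop}

\begin{proof}
Let $\tr\colon B\to K^N$ be the coefficient of the standard monomial whose exponents all equal $N-1$. Under the pairing $\tr(\Phi\Psi)$, the standard basis is dual to itself up to a permutation. Hence $\Phi\in\Lambda$ if and only if $\tr(\Phi\Lambda)\subset\OO^N$. Comparing coefficients of $(\eps\delta)^{N-1}$ and using \eqref{eq:cartier}, we get
\begin{equation}\label{eq:socle}
\tr\big(g(\eps\delta)^{N-1}\big)=\Tr_x(g)=\Tr_u(gJ^{1-N}).
\end{equation}

(i) We have $\Tr_u(\OO)\subset\OO^N$. So for $g\in w^{N\varphi}\OO$, formula \eqref{eq:socle} shows that $g(\eps\delta)^{N-1}\in\Lambda$. Since $\binom{N-1}{b}=\pm1$ in $k$ for $b<N$, Hasse derivatives give $g\eps^j\delta^i\in\Lambda$ for all $j,i$.

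(ii) Let $\tau^*=(N-1,\dots,N-1)$. Suppose that $g(\eps\delta)^{N-1}\in\Lambda$ has exponent $(N-1,N-1,\tau^*,s)$. If $s=(N-1)\varphi-1$, then $w^{-1}t^{\tau^*}$ occurs in $gJ^{1-N}$. So $w^{-N}$ occurs in \eqref{eq:socle}, which contradicts $\tr(\Lambda)\subset\OO^N$. On the other hand, (L2) lets us increase $s$ by any integer $\ge c$, by multiplying by a polynomial in $x,z+\eps,z'+\delta$. Therefore
\begin{equation}\label{eq:top}
s\ge(N-1)\varphi-c.
\end{equation}

Identify $\Delta$ with the set of vectors of $\mathbb N^{n+1}$ with sum $N-1$. For $\xi\in\Delta$, let $\xi_0,\dots,\xi_n$ be the cyclic shifts of $\xi$. Every coordinate of $\xi_0+\dots+\xi_n$ equals $N-1$. Multiplying $n+1$ elements of $\Lambda$ and applying \eqref{eq:top}, we obtain for every $i<N$:
$$\sigma_i(\xi_0)+\sigma_{N-1-i}(\xi_1)+\sigma_0(\xi_2)+\dots+\sigma_0(\xi_n)\ge(N-1)\varphi-c.$$
By \eqref{eq:derive} we have $\sigma_0\le\sigma_i$, so we may replace $\sigma_0$ by $\sigma_i$ in the last $n-1$ terms. Now sum over $\xi$ and $i$. Each of the $n+1$ terms gives the sum in the statement, and (ii) follows.

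(iii) Set $M_{j,i}:=\OO/(\Lambda_{j,i}+(t)^{N-j})$. The monomials $w^st^\tau$ with $|\tau|<N-j$ and $s<\sigma_i(j,\tau)$ are linearly independent in $M_{j,i}$. So the bound in (ii) also holds for $\sum\dim M_{j,i}$.

Multiplication by $w^N$ induces an endomorphism $\theta$ of $M_{j,i}$, and $\theta^\varphi=0$ by (i). Its Jordan blocks have size at most $\varphi$, hence
$$\dim(M_{j,i}/\theta^eM_{j,i})\ge\frac e\varphi\dim M_{j,i}.$$
It follows that
$$\sum_{j,i}\rho_{j,i}=eN^2\,\#\Delta-\sum_{j,i}\dim\frac{M_{j,i}}{\theta^eM_{j,i}}\le\frac{eN^{n+2}}{n!}-\frac{eN^{n+2}}{(n+1)!}+O(N^{n+1}).\qedhere$$
\end{proof}

\section{Proofs of the main results}

\subsection{The projective inequality}
Let $Y\subset\PP^r$ be admissible, and use the notation of \S\ref{ssec:gauss}. The statement of Theorem \ref{thm:proj} does not depend on the desingularization.

The base locus of $|K_X+(n+2)H|=|G+F|$ is contained in $F$. So we may choose $\pi$, before the linear forms, in such a way that the moving part $|L|$ of this system is free. Then
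$$L=G+E,\qquad 0\le E\le F,\qquad L^n\le\vol(K_X+(n+2)H).$$
Take general $T_1,\dots,T_{n-1}\in H^0(L)$. Let $S$ be the smooth surface defined by $T_1,\dots,T_{n-2}$, and let $C\subset S$ be the smooth curve defined by all the $T_i$. For each vertical component $\Sigma$, fix a function $\psi_\Sigma$ as in the definition. We record four properties of these data.

\smallskip
(a) \emph{The curve $C$ is irreducible, meets $F_{\rm red}$ transversally and misses $F\cap G$. The map $\pi'|_C$ is birational onto its image, and each $\psi_\Sigma$ restricts to a nonzero rational function on $C$.} This follows from Bertini's theorem.

(b) \emph{If $\Sigma$ is canonical, then $\pi(C)\cap\Sigma$ is empty and $\pi(S)\cap\Sigma$ is finite.} Indeed, $\pi_*\omega_X$ is $(n+1)$-regular by the Grauert--Riemenschneider and Kawamata--Viehweg vanishing theorems, and it equals the line bundle $\omega_Y$ near $\Sigma$. So near $\Sigma$ the system $|L|$ comes from a free system on $Y$. Since $\dim\Sigma\le n-2$, the claim follows.

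(c) \emph{The intersection form on the components of $E|_S$ is negative semidefinite.} It suffices to check this over one $\Sigma$ at a time. If $\Sigma$ is canonical, the curves in question are contracted by $\pi|_S$, by (b). If $\Sigma$ is vertical, they are disjoint from the polar divisor of $\psi_\Sigma|_S$, which is nef and nonzero. In both cases the Hodge index theorem applies.

By (b), each $y\in C\cap E$ lies over a vertical $\Sigma$. Let $\Gamma\subset C$ be the finite subscheme supported on $C\cap E$ and defined at each point by the corresponding $\psi_\Sigma$.

(d) \emph{There is $l_0$ such that $H^0(X,lL)\to H^0(\Gamma,lL)$ is onto for all $l\ge l_0$.} Indeed, a large multiple of $L$ maps $X$ birationally onto a normal variety. This map is an isomorphism over the complement of a subset of codimension $\ge2$, which the image of $C$ misses. So the claim holds for one value $l_0$, and then for larger values because $|L|$ is free.

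\smallskip
All these data are defined over a finitely generated ring. We specialize them to a general closed point of its spectrum, and extend scalars to the algebraic closure $k$ of the residue field. This preserves smoothness, freeness, intersection numbers, $h^0(K_X)$, condition (L2) at the points of $C\cap E$, and the properties listed here and in \S\ref{ssec:gauss}. Until the end of this subsection we work over $k$, with the same notation. It is enough to prove that
\begin{equation}\label{eq:goal}
(n+1)!\,h^0(K_X)\le LC-\frac{n-1}{n+2}\,G^{n-2}\Pi.
\end{equation}
Denote by $C_m\subset X$ the subscheme defined by $\II_C^m$.

\begin{lem}\label{lem:curve}
The following estimates hold uniformly for $0\le j<N$, where $m=N-j$.
\begin{enumerate}
\item[(i)] $h^0(X,\II_C^m(mL+jE))=o(N^n)$.
\item[(ii)] $h^0(C_m,mG)\le\frac{m^n}{n!}(LC-n\,EC)+O(N^{n-1})$.
\item[(iii)] Let $\kappa_{j,i}$ be the number of conditions imposed on $H^0(X,mG)$ by vanishing to order $\ge i$ at the generic points of $\Pi$. Then
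$$\sum_{i<m}\kappa_{j,i}\ge\frac{(n-1)\,m^{n+1}}{(n+1)!}\,G^{n-2}\Pi-O(N^n).$$
\end{enumerate}
\end{lem}

\begin{proof}
(i) Filter the sections by their order $v$ along $S$. The sheaf $\II_S^v/\II_S^{v+1}$ is a direct sum of copies of $\OO_S(-vL)$.

For $v\le m$, the leading coefficients of a section lie in
$$H^0(S,(m-v)(L-C)+jE)=H^0(S,jE).$$
By (c) the divisor $E|_S$ is not big, so this space has dimension $o(N^2)$. The total number of copies for $v\le m$ is $O(N^{n-2})$. For $v>m$, the leading coefficients lie in $H^0(S,jE-(v-m)L)$, which vanishes because $E|_S$ is not big.

(ii) The conormal bundle of $C$ is $\OO_C(-L)^{\oplus(n-1)}$. Hence
$$h^0(C_m,mL)\le\sum_{v<m}\binom{v+n-2}{n-2}\big((m-v)LC+1\big)=\frac{m^n}{n!}LC+O(N^{n-1}).$$
The space $H^0(C_m,mG)$ is the kernel of the restriction of $H^0(C_m,mL)$ to the finite scheme $Z:=C_m\cap mE$. This scheme has length
$$m\binom{m+n-2}{n-1}EC=\frac{m^n}{(n-1)!}EC+O(N^{n-1}).$$
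So it suffices to show that both the maps
$$H^0(X,mL)\to H^0(mE,mL)\to H^0(Z,mL)$$
have cokernel of dimension $O(N^{n-1})$. For the first one this holds because $G$ is nef, so that $h^1(X,mG)=O(m^{n-1})$ \cite[VI.2.15]{Ko}.

For the second one, note that the parts of $E$ over different components $\Sigma$ are disjoint. So the $\psi_\Sigma$ define a regular function $\psi$ on the scheme $mE$, which we take to be $0$ over the nonvertical components. Consider the following sections on $mE$:
$$T^\tau\psi^b h,\qquad |\tau|\le m-l_0,\quad b\ge0,\quad h\in H^0(X,(m-|\tau|)L).$$
The function $\psi$ is nilpotent on $C\cap mE$. So by (d), for fixed $\tau$ the products $\psi^bh$ span the sections of $(m-|\tau|)L$ on $C\cap mE$. Filtering by the powers of $\II_C$, we see that our sections span $H^0(C_{m-l_0}\cap mE,mL)$ when $m>l_0$. The length of this scheme differs from that of $Z$ by $O(N^{n-1})$.

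(iii) By (G1) there are $s_1,s_2\in H^0(G)$ that generate the maximal ideal at each generic point of $\Pi$. By (G2), $|G|$ maps $\Pi_{\rm red}$ birationally onto its image. So the restriction of $H^0(X,lG)$ to $\Pi_{\rm red}$ has rank
$$r_l\ge \frac{l^{n-2}}{(n-2)!}\,G^{n-2}\Pi-O(l^{n-3}).$$
The spaces $s_1^as_2^bH^0((m-a-b)G)$ with $a+b<i$ show that $\kappa_{j,i}\ge\sum_{v<i}(v+1)r_{m-v}$. Now sum over $i<m$ and use $\int_0^mv(m-v)^{n-1}dv=m^{n+1}/(n(n+1))$.
\end{proof}

Let $V:=x_0^{n+2}H^0(K_X)$, regarded as a subspace of $H^0(L)$. We apply \S\ref{ssec:frob} to $K=k(X)$ and to the affine coordinates $x_1,\dots,x_n,z,z'$. We trivialize $L$ by a rational section and $NL$ by its $N$-th power.

Let $W\subset B$ be the $k$-span of the products $h^N\mu$, where $h\in V$ and $\mu$ is a standard monomial. The standard monomials are independent over $K^N$, so
\begin{equation}\label{eq:dimW}
\sum_{j,i<N}\dim W_{j,i}=\dim W=N^{n+2}h^0(K_X).
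\end{equation}
As a space of rational sections of $NL$, the space $W_{j,i}$ does not depend on the trivialization.

\begin{lem}\label{lem:vanish}
One has $W_{j,i}\subset H^0(NL-jG)$. If $i+j<N$, then the elements of $W_{j,i}$, as sections of $NL-jG$, vanish to order $\ge i$ at the generic points of $\Pi$.
\end{lem}

\begin{proof}
Let $\Phi=\sum h_l^Na_l(x,z+\eps,z'+\delta)\in W$ have initial term $g\eps^j\delta^i$. The polynomials $a_l$ have degree at most $(n+2)N$, and the $h_l$ vanish on $(n+2)H_0$. Hence $g$ is a regular section of $NL$ that vanishes on $jH_0$. By \eqref{eq:derive}, for the remaining assertions we may assume $v:=i+j<N$.

Let $\xi$ be a generic point of $R$ or of $\Pi$, and trivialize $L$ at $\xi$. By (G3), the conormal module $\mathcal C\subset\OO_{X,\xi}^{\oplus(n+2)}$ of $\pi'$ is a direct summand of rank $2$.

Let $P$ be the local ring of $\PP^{n+2}$ at the generic point of $\pi'(X)$; its residue field is $K$. Lift $h_l$ to $\tilde h_l\in P$ and set $\tilde\Phi=\sum\tilde h_l^Na_l$. In degrees $<N$, the Taylor expansion of $\tilde\Phi$ along $\pi'(X)$ in all $n+2$ directions is obtained by expanding the $a_l$ alone. So it has coefficients in $\OO_{X,\xi}$.

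The lowest nonzero form $\Theta$ of this expansion lies in $\Sym(\mathcal C\otimes K)$. Since $\partial_z,\partial_{z'}$ are a basis of the generic normal space, $\Theta$ has degree $v$, and $\Theta(\eps\partial_z+\delta\partial_{z'})$ is the degree $v$ part of $\Phi$. Since $\mathcal C$ is a direct summand, $\Theta\in\Sym^v\mathcal C$.

Trivialize $\det\mathcal C$ and consider the linear form $\nu=(\,\cdot\,)\wedge\partial_{z'}\in\mathcal C$. The form $\Theta$ is divisible by $\nu^j$ over $K$. The coefficients of $\nu$ are coprime, because $\partial_{z'}$ vanishes only along $\Pi$. By Gauss's lemma, $\Theta=\nu^j\Theta'$ with $\Theta'\in\Sym^i\mathcal C$. Therefore
$$g=(\partial_z\wedge\partial_{z'})^j\,\Theta'(\partial_{z'}).$$
The first factor is an equation of $jR$. The second vanishes to order $\ge i$ along $\Pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:proj}]
Fix $j,i<N$ and set $m=N-j$. Then
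$$D:=NL-jG=mL+jE=mG+NE.$$
Regard $U:=H^0(X,mG)$ as the subspace of $H^0(X,D)$ of sections vanishing on $NE$. Restrict $W_{j,i}+U$ first to $C_m$ and then to $C_m\cap NE$. The kernel of the first restriction is bounded by Lemma \ref{lem:curve} (i). The kernel of the second is contained in $H^0(C_m,mG)$.

To bound the image, let $y\in C\cap E$, and let $e_y\le\varphi_y$ be the multiplicities of $E$ and $F$ at $y$. By (a), a local equation $w$ of $F_{\rm red}$ and local equations $t_l$ of the $T_l$ are regular parameters at $y$. Moreover $y\notin G$, so (L1) holds with $\varphi=\varphi_y$, and (L2) holds as well. Trivializing $L$ at $y$, we have $W\subset\Lambda$.

Since $U$ maps to zero, the image at $y$ has dimension at most the number $\rho_{j,i}(y)$ of Proposition \ref{prop:local} (iii), taken with $e=e_y$. Thus
$$\dim(W_{j,i}+U)\le\frac{m^n}{n!}(LC-n\,EC)+\sum_y\rho_{j,i}(y)+o(N^n).$$

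If $i<m$, Lemma \ref{lem:vanish} and (G2) show that $W_{j,i}\cap U$ has codimension at least $\kappa_{j,i}$ in $U$. In this case $\dim W_{j,i}\le\dim(W_{j,i}+U)-\kappa_{j,i}$.

Now sum over $j$ and $i$, divide by $N^{n+2}$ and let $N\to\infty$. We have $\sum_ye_y=EC$. So \eqref{eq:dimW}, Proposition \ref{prop:local} (iii) and Lemma \ref{lem:curve} (iii) give
$$h^0(K_X)\le\frac{LC-n\,EC}{(n+1)!}+\frac{n\,EC}{(n+1)!}-\frac{n-1}{(n+2)!}\,G^{n-2}\Pi.$$
This is \eqref{eq:goal}.
\end{proof}

\subsection{The Severi inequality}

\begin{proof}[Proof of Theorem \ref{thm:severi}]
Denote by $a\colon X\to A$ the natural map. We may assume that the Gauss map of $Y\subset A$ is a morphism on $X$. It gives an exact sequence of vector bundles
$$0\to\TT\to a^*T_A\to\NN\to0,$$
with $\TT$ of rank $n$. Set $\beta:=c_1(\NN)^{n-2}c_2(\NN)$.

Embed $A$ in $\PP^r$ by a very ample line bundle $H$. Let $X^{(d)}$ be a connected component of the base change of $X$ by multiplication by $d$ on $A$, and let $k_d$ be the degree of the \'etale cover $X^{(d)}\to X$. The induced map $a_d\colon X^{(d)}\to A$ is birational onto its image $Y^{(d)}$.

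The variety $Y^{(d)}$ is an irreducible component of an \'etale cover of $Y$. Each connected component of its singular locus maps into a component $\Sigma$ of $\Sing Y$, and it is vertical, respectively canonical, if $\Sigma$ is. So $Y^{(d)}$ is admissible.

Since $a_d^*H$ is numerically the pull-back of $d^{-2}a^*H$, we have
$$\vol\big(K_{X^{(d)}}+(n+2)a_d^*H\big)=k_d\vol\Big(K_X+\frac{n+2}{d^2}\,a^*H\Big).$$
The tautological subbundle of the projective Gauss map of $Y^{(d)}$ is an extension of the pull-back of $\TT$, twisted by $\OO(-1)$, by $\OO(-1)$. Hence $\gamma(Y^{(d)})/k_d\to\beta$ as $d\to\infty$. Finally, generic vanishing \cite{GL} and semicontinuity give
$$h^0(K_{X^{(d)}})\ge\chi(K_{X^{(d)}})=k_d\,\chi(K_X).$$
Apply Theorem \ref{thm:proj} to $Y^{(d)}$ and let $d\to\infty$. By the continuity of the volume,
$$\vol(K_X)\ge(n+1)!\,\chi(K_X)+\frac{n-1}{n+2}\,\beta.$$

It remains to show that $\beta\ge q-n-1$. Since $X$ is of general type, $q\ge n+1$, and we may assume $q\ge n+2$. For the same reason the Gauss map is generically finite \cite[(4.14)]{GH}, so $\det\NN$ is free and big. Let $S$ be the intersection of $n-2$ general members of $|\det\NN|$. Then $\beta=c_2(\NN|_S)\ge0$.

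No nonzero $1$-form on $A$ vanishes on $\TT|_S$. Indeed, $H^0(\Omega^1_A)\to H^0(\Omega^1_X)$ is injective because $Y$ generates $A$, and $H^0(\Omega^1_X)\to H^0(\Omega^1_S)$ is injective by Kawamata--Viehweg vanishing and Hodge symmetry.

If $\beta=0$, then general sections give an exact sequence
$$0\to\OO_S^{\oplus(q-n-1)}\to\NN|_S\to\det\NN|_S\to0,$$
which splits by Kawamata--Viehweg vanishing. A trivial quotient of $\NN|_S$ yields a $1$-form of the kind just excluded. So $\beta>0$.

Consider the map from the bundle of lines in $\TT|_S$ to $\PP^{q-1}$. Its source has dimension $n+1$ and its image is nondegenerate. The pull-back of the hyperplane class has top self-intersection $c_2(\NN|_S)=\beta>0$. So the image has dimension $n+1$ and degree at most $\beta$. A nondegenerate variety of this dimension in $\PP^{q-1}$ has degree at least $q-n-1$.
\end{proof}

\subsection{The case of equality}
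We need to know that an isolated noncanonical singular point of a divisor makes \eqref{eq:main} strict. This is a second application of the local estimate.

\begin{prop}\label{prop:strict}
Let $(Y,o)$ be an isolated hypersurface singularity of dimension $n\ge3$, with local ring $\OO_o$ and resolution $\pi\colon X\to Y$. Define $I\subset\OO_o$ by $\pi_*\omega_X=I\omega_Y$, and let $e(I)$ be its Hilbert--Samuel multiplicity.

If $I\ne\OO_o$, then $e(I)<(n+1)!\,\ell(\OO_o/I)$.
\end{prop}

\begin{proof}
By finite determinacy we may assume $\OO_o=P/(f)$, where $P$ is the local ring at the origin of the affine space with coordinates $x_1,\dots,x_n,z$. Choose $\pi$ to be an isomorphism away from $o$ and such that $I\OO_X$ is invertible.

General elements $T_1,\dots,T_{n-1}\in I$ form a regular sequence, and $\bar\OO:=\OO_o/(T)$ is reduced. The normalization $C$ of this curve is cut out on $X$ by the strict transforms of the $T_l$, and it meets the exceptional divisor transversally at general points $y$.

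At each $y$ we have regular parameters $w,t_1,\dots,t_{n-1}$ with
$$I\OO_{X,y}=(w^{b_y}),\qquad T_l=w^{b_y}t_l,\qquad e(I)=\sum_yb_y.$$
Conditions (L1) and (L2) hold at $y$, with $z'=0$. The derivative $f_z$ is a unit times a power of $w$. Since $dx/f_z$ generates $\omega_Y$, the form $w^{b_y}dx/f_z$ is regular, so this power is at most $b_y+\varphi_y$.

Specialize these data to characteristic $p$ as before. Since $z'=0$, we have $\delta\in\Lambda$. So $\sigma_i$ does not depend on $i$, and we denote it by $\sigma^y$.

Let $\tilde I\subset P$ be the preimage of $I$, and let $\tilde I^{[N]}$ be the ideal generated by the $N$-th powers of its elements. Let $I_j\subset\OO_o$ be the image of $(\tilde I^{[N]}:f^j)$. Frobenius is flat on $P$ \cite{Ku} and $f^N\in\tilde I^{[N]}$. Filtering by the powers of $f$, we get
$$N^{n+1}\ell(\OO_o/I)=\ell(P/\tilde I^{[N]})=\sum_{j<N}\ell(\OO_o/I_j)=\sum_{j<N}\sum_\tau\ell(\bar\OO/I_{j,\tau}).$$
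Here $I_{j,\tau}\subset\bar\OO$ is the ideal of coefficients of $T^\tau$ in the initial terms of elements of $I_j$, taken in ${\rm gr}_{(T)}\OO_o=\bar\OO[T]$.

Let $g\in I_j$ have initial term $hT^\tau$. Choose a lift $\tilde g$ with $f^j\tilde g\in\tilde I^{[N]}$, and substitute $z+\eps$ for $z$ in $f^j\tilde g$. We obtain an element of $w^{Nb_y}\Lambda$ with initial term $f_z^jg\,\eps^j$. Hence
$$\ord_yh\ge\lambda_y(j,\tau):=(N-j-|\tau|)\,b_y-j\varphi_y+\sigma^y(j,\tau).$$
As $\bar\OO$ has finite colength in its normalization, it follows that
\begin{equation}\label{eq:length}
\ell(\bar\OO/I_{j,\tau})\ge\sum_y\max\{\lambda_y(j,\tau),0\}-O(1).
\end{equation}
Both $j$ and $N-1-j-|\tau|$ have average $(N-1)/(n+1)$ on $\Delta$. So by Proposition \ref{prop:local} (ii), the indices in $\Delta$ contribute at least
$$\frac{e(I)\,N^{n+1}}{(n+1)!}-O(N^n).$$
It remains to find a further contribution of order $N^{n+1}$ outside $\Delta$.

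Fix a point $y$ and a small $\eta>0$. The positive constants $c_1,c_2,c_3$ below do not depend on $\eta$ or $N$, and $N$ is large with respect to $\eta$. The set
$$\Delta':=\{(j,\tau)\mid j\le\eta N,\ \ N\le|\tau|\le(1+\eta)N,\ \ \tau_l<N\text{ for all }l\}$$
is disjoint from $\Delta$. Since $n\ge3$, it has at least $c_1\eta^2N^n$ elements.

Put $c_2=2b_y+\varphi_y+1$, and call $(j,\tau)\in\Delta'$ \emph{low} if $\sigma^y(j,\tau)\le c_2\eta N$. If $(j,\tau)$ is not low, then $\lambda_y(j,\tau)\ge\eta N$.

If $(j,\tau)$ is low, then by (L2) the ring $\Lambda$ contains an element of exponent $(j,0,\tau,s)$ for each integer $s$ between $(c_2+1)\eta N$ and $(c_2+2)\eta N$. Set $D=\lfloor(c_2+2)\eta N\rfloor+1\le N$. All these elements are linearly independent modulo the ideal
$$(\delta,\ \eps^D,\ w^D,\ t_1^N,\dots,t_{n-1}^N).$$
Modulo this ideal, the elements of $\OO_{X,y}^N$ become constants. The standard monomials of degree $\ge2D$ vanish, because $x_l$ and $z+\eps$ lie in $(w,\eps)$. So the image of $\Lambda$ has dimension at most $(2D)^{n+1}$, and there are at most $c_3\eta^nN^n$ low indices.

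Since $n\ge3$, for small $\eta$ at least half of the indices in $\Delta'$ are not low. By \eqref{eq:length} they contribute at least $\frac12c_1\eta^3N^{n+1}-O(N^n)$. Letting $N\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equality}]
By Theorem \ref{thm:severi}, equality forces $q=n+1$, so we assume this. Then $Y$ is a normal ample divisor, $\omega_Y=\OO_Y(Y)$, and $(n+1)!\,\chi(\omega_Y)=Y^{n+1}$. If $Y$ has canonical singularities, then $\vol(K_X)=Y^{n+1}$ and $\chi(K_X)=\chi(\omega_Y)$, so equality holds.

Otherwise $a_*\omega_X=\II\omega_Y$, where the ideal $\II$ is cosupported on a nonempty finite set of isolated singular points $o$. By Grauert--Riemenschneider vanishing,
$$(n+1)!\,\chi(K_X)=Y^{n+1}-(n+1)!\sum_o\ell(\OO_o/\II_o).$$
Sections of $\II^m\omega_Y^{m}$ pull back to regular $m$-canonical forms on $X$, hence
$$\vol(K_X)\ge Y^{n+1}-\sum_oe(\II_o).$$
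Proposition \ref{prop:strict} now gives $\vol(K_X)>(n+1)!\,\chi(K_X)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:theta}]
The Albanese image of $X$ is birational to $X$, so it is not fibred by tori. Hence $\chi(K_X)\ge1$ by \cite[Theorem 3]{EL}, and the inequality follows from Theorem \ref{thm:severi}.

If equality holds, then $\chi(K_X)=1$, and by Theorem \ref{thm:equality} the variety $Y$ is an ample divisor with $Y^{n+1}=(n+1)!$. Conversely, an irreducible theta divisor is normal with rational, hence canonical, singularities \cite[Theorem 1]{EL}. So its volume is $(n+1)!$.
\end{proof}

\begin{thebibliography}{BPS2}

\bibitem[Ba]{Ba} M.A.~Barja, \emph{Generalized Clifford--Severi inequality and the volume of irregular varieties}, Duke Math. J. \textbf{164} (2015), 541--568.

\bibitem[BPS1]{BPS1} M.A.~Barja, R.~Pardini, L.~Stoppino, \emph{Linear systems on irregular varieties}, J. Inst. Math. Jussieu \textbf{19} (2020); arXiv:1606.03290.

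\bibitem[BPS2]{BPS2} M.A.~Barja, R.~Pardini, L.~Stoppino, \emph{Higher dimensional Clifford--Severi equalities}, arXiv:1806.03005.

\bibitem[BK]{BK} M.~Brion, S.~Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Progr. Math. \textbf{231}, Birkh\"auser, 2005.

\bibitem[DH]{DH} T.H.~Dinh, T.H.~Ha, \emph{Frobenius dilation of Hilbert function, Demailly's conjecture, and varieties of powers}, arXiv:2609.06767.

\bibitem[DL]{DL} J.~Du, S.~Ling, \emph{A Severi type inequality for surfaces with birational Albanese morphism}, arXiv:2612.21410.

\bibitem[EL]{EL} L.~Ein, R.~Lazarsfeld, \emph{Singularities of theta divisors and the birational geometry of irregular varieties}, J. Amer. Math. Soc. \textbf{10} (1997), 243--258.

\bibitem[GL]{GL} M.~Green, R.~Lazarsfeld, \emph{Deformation theory, generic vanishing theorems, and some conjectures of Enriques, Catanese and Beauville}, Invent. Math. \textbf{90} (1987), 389--407.

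\bibitem[GH]{GH} P.~Griffiths, J.~Harris, \emph{Algebraic geometry and local differential geometry}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{12} (1979), 355--452.

\bibitem[Ji]{Ji} Z.~Jiang, \emph{On Severi type inequalities}, arXiv:1901.11207.

\bibitem[Kl]{Kl} S.~Kleiman, \emph{The transversality of a general translate}, Compositio Math. \textbf{28} (1974), 287--297.

\bibitem[Ko]{Ko} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Ku]{Ku} E.~Kunz, \emph{Characterizations of regular local rings of characteristic $p$}, Amer. J. Math. \textbf{91} (1969), 772--784.

\bibitem[LM]{LM} R.~Lazarsfeld, M.~Musta\c t\u a, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{42} (2009), 783--835.

\bibitem[MP]{MP} M.~Mendes Lopes, R.~Pardini, \emph{Severi type inequalities for irregular surfaces with ample canonical class}, Comment. Math. Helv. \textbf{86} (2011), 401--414.

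\bibitem[Pa]{Pa} R.~Pardini, \emph{The Severi inequality $K^2\ge4\chi$ for surfaces of maximal Albanese dimension}, Invent. Math. \textbf{159} (2005), 669--672.

\bibitem[Re]{Re} M.~Reid, \emph{$\pi_1$ for surfaces with small $K^2$}, Lecture Notes in Math. \textbf{732}, Springer, 1979, 534--544.

\bibitem[Zh]{Zh} T.~Zhang, \emph{Severi inequality for varieties of maximal Albanese dimension}, Math. Ann. \textbf{359} (2014), 1097--1114.

\end{thebibliography}
\end{document}
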